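# Asai–Flach classes, zeta elements, and a divisibility in the main conjecture for GO(4)

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1. Overview

Let $F$ be a real quadratic field of discriminant $\Delta$. Let $\Pi$ be the unitary cuspidal representation of a Hilbert newform over $F$, of level $\mathfrak N$ and weight $(k_1+2,k_2+2)$, with $k_1>k_2\ge0$ of equal parity. Its $p$-adic Asai representation $V$ has dimension 4 and weight $w=k_1+k_2+2$. We call an integer $j$ *critical* if $k_2<j\le k_1$.

Grossi, Loeffler and Zerbes [GLZ, Theorem A] prove that $H^1_f(\mathbb Q,V^*(-j))=0$ for critical $j$. They also prove one divisibility in the Iwasawa main conjecture, up to a power of $p$. They assume that $p$ splits, that $\Pi$ is unramified and ordinary at $p$, that $V$ has big image, and that the Euler factor at $p$ vanishes at no power of $p$. Their proof moves the Euler system of [LLZ] in Hida families [LS]. For finite slope, $p$-adic Asai $L$-functions have since been constructed in [KL].

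We extend the divisibility to non-ordinary and to inert primes, with no big image hypothesis. At these primes there is in general no Greenberg Selmer group, so we use Kato's form of the main conjecture. It involves a *zeta element* in the exterior square of Iwasawa cohomology, which we have to construct.

### 1.2. Main results

Fix $\overline{\mathbb Q}_p\cong\mathbb C$, and a large finite extension $L/\mathbb Q_p$ with integers $\mathcal O$. Put $\Lambda=\mathcal O[[\mathbb Z_p^\times]][1/p]$. Let $\mathcal W$ be the space of characters $\kappa$ of $\mathbb Z_p^\times=\operatorname{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)$. For $\chi$ of finite order, $j+\chi$ denotes $x\mapsto x^j\chi(x)$. For a large finite set of primes $S$, put
$$\mathbf H^1=H^1_{\rm Iw}(G_S,V^*),\qquad \mathbf H^2=\ker\Big(H^2_{\rm Iw}(G_S,V^*)\to\bigoplus_{v\in S}H^2_{\rm Iw}(\mathbb Q_v,V^*)\Big).$$
Write $D=\mathbb D_{\rm cris}(V)$.

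**Assumption 1.1.** The prime $p$ is odd and prime to $\Delta\mathfrak N$, and $V$ is absolutely irreducible. Moreover:

(a) the four eigenvalues of $\varphi$ on $D$ are distinct;

(b) if $p$ is inert, then $p^{w/2}$ is not a root of the quadratic Hecke polynomial at $p$, and the 2-dimensional representation of $\Pi$ is not locally at $p$ a direct sum of two ramified characters.

Irreducibility is automatic for non-CM forms. Condition (a) holds at every split ordinary prime, since the four slopes are distinct there. So the hypotheses of [GLZ] imply ours. The last condition in (b) can fail only if the slopes of the Hecke polynomial are $k_2+1$ and $k_1+1$.

**Theorem A.** *Under Assumption 1.1:*

1. *$\mathbf H^2$ is a torsion $\Lambda$-module, and $\mathbf H^1$ is free of rank 2.*
2. *There are $\mathbf z\in\bigwedge^2_\Lambda\mathbf H^1$ and non-zero $\omega_j\in\bigwedge^2(D/\operatorname{Fil}^{k_1+1})^*\otimes\overline{\mathbb Q}_p$ such that*
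$$\exp^*\mathbf z(j+\chi)=L^{(p)}(V(\chi),1+j)\,\omega_j$$
*for all critical $j$ and all $\chi$. This determines $\mathbf z$ up to a scalar.*
3. *$\operatorname{char}_\Lambda\mathbf H^2$ divides $\operatorname{char}_\Lambda\big(\bigwedge^2\mathbf H^1/\Lambda\mathbf z\big)$.*

Here $L^{(p)}$ is the primitive $L$-function with its factor at $p$ removed. The element $\mathbf z$ is bounded even when $\Pi$ is not ordinary. The theorem is an Asai analogue of [Kat, Theorems 12.4 and 12.5].

**Corollary B.** *Under Assumption 1.1:*

1. *$H^1_f(\mathbb Q,V(j+\chi)^*)=0$ for all critical $j$ and all $\chi$.*
2. *If $p$ is split and $\Pi$ is ordinary, the characteristic ideal of the dual Greenberg Selmer group divides the $p$-adic Asai $L$-function in $\Lambda$.*

We do not prove the opposite divisibility. We also do not compare $\omega_j$ with Deligne's period, so, as in [GLZ], powers of $p$ are not controlled.

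The main step is an explicit reciprocity law (Theorem 6.2), proved directly at critical twists in completed cohomology. It rests on a form of Pan's weight-one calculation [Pan, Theorem 5.4.6] and on the results of Rodríguez Camargo [RC].

Several other ideas are borrowed.

- The unbounded classes and their local condition are modelled on [LZ2].
- The proof of the norm relation follows [LSZ] and [Gro].
- The use of Bockstein maps, commutators and maximal minors in §8 appears in Xu's work [Xu], which builds on work of Fan and Wan. There it treats the height-one prime above $p$; here we treat the others.
- The boundedness of $\mathbf z$ uses Dwork's logarithmic growth argument.

## 2. Conventions

### 2.1. Groups and towers

Let $G=\{g\in\operatorname{Res}_{F/\mathbb Q}\mathrm{GL}_2:\det g\in\mathbb G_m\}$, and let $\iota:H=\mathrm{GL}_2\hookrightarrow G$. Both groups act on row vectors by $g\cdot x=xg^{-1}$. The towers $Y_G$ and $Y_H$ classify identifications of row vectors with the adelic Tate module.

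Put $e=(0,1)$, $e'=(1,0)$, $\nu=\det^{-1}$ and $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Let $P\subset H$ be the stabiliser of $e$. The Lie algebras $\mathfrak g,\mathfrak h$ are taken over $L$. The two embeddings of $F$ give row-vector representations $\mathrm{St}_i$ and Casimir operators $\Omega_i$. Put $W_i=\operatorname{Sym}^{k_i}\mathrm{St}_i$.

At infinite level the Weil pairing gives a generator $\tau$ of $\mathbb Z_p(1)$, on which $G(\mathbb Z_p)$ acts by $\nu$. We write $\widetilde{R\Gamma}_c$ for compactly supported completed cohomology over $\overline{\mathbb Q}$, of $Y_G$ unless stated otherwise. Derived locally analytic vectors are understood as in [RC, §2.3]. We enlarge $L$ and $S$ freely.

### 2.2. The Asai representation

By [BL], a cuspidal Hecke eigenspace in the cohomology of $Y_G$ is a sum of copies of its Asai representation, whenever that is irreducible. By local–global compatibility and the Ramanujan conjecture for Hilbert forms, $V$ is pure at every prime. With geometric Frobenii, $L(V,s)=L(\Pi,\mathrm{As},s-w/2)$. The values $L(V(\chi),1+j)$ at critical $j$ are non-zero, by [Sha] and the functional equation.

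We have $D=D_1\otimes D_2$, where $D_i$ is 2-dimensional with a Hodge line $l_i$ in degree $k_i+1$.

- For split $p$, the eigenvalues of $\varphi$ are the products of a root $\alpha_1,\beta_1$ with a root $\alpha_2,\beta_2$ of the two Hecke polynomials. Each product is a *refinement*.
- For inert $p$, $\varphi$ exchanges the factors. Its eigenvalues are the two Hecke roots $\alpha,\beta$, which are the *refinements*, and $\pm\sqrt{\alpha\beta}$.

A refinement $\alpha$ has an eigenvector $\xi_\alpha=\xi_1\otimes\xi_2$. We call it *non-critical* if $\xi_\alpha\notin\operatorname{Fil}^1D$, that is, if $\xi_i\notin l_i$ for both $i$. Each $l_i$ excludes at most one root. In the inert case, if they exclude different roots, the local representation is a sum of two ramified characters. So a non-critical $\alpha$ exists, and we fix one.

Let $x\in H^1(\mathbb Q_p,V(j+\chi)^*)$, and take $L$ so that $\chi$ is trivial on $G_L$. Then $x$ gives an extension of $V$ by $L(-j)$, with a connecting map
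$$D\to H^1(G_L,B_{\rm dR}(-j))=L\cdot\log\chi_{\rm cyc}.$$
By Kato's formula this is $\exp^*x$, up to a universal sign. It kills $\operatorname{Fil}^{j+1}D$.

## 3. Setup: completed cohomology

### 3.1. Low degrees

**Lemma 3.1.** *We have $\widetilde H^0_c=\widetilde H^1=0$, and $\Omega_1-\Omega_2$ kills $\widetilde H^{1,\rm la}_c$.*

*Proof.* The first vanishing is clear. By the congruence subgroup property [Ser], $H^1$ of a component with finite coefficients is a group of characters of the level subgroup of $\mathrm{SL}_2(\mathbb A_{F,f})$. Characters of the $p$-part die in the tower, and the tame part has finite abelianisation. So $\widetilde H^1=0$ rationally.

Hence $\widetilde H^1_c$ is a quotient of the space of continuous functions on the cusps. These are left-invariant under unipotent matrices, and under $\operatorname{diag}(\epsilon,\epsilon^{-1})$ for a unit $\epsilon$ of infinite order. The two $p$-adic logarithms of $\epsilon$ are opposite and non-zero. So the two coroots act alike on the left, and $\Omega_1=\Omega_2$. ∎

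**Note 3.2.** Let $M$ be a $\mathfrak g$-module, or a locally analytic representation, on which $\Omega_1-\Omega_2$ is invertible. Then $R\operatorname{Hom}(M,\widetilde{R\Gamma}{}^{\rm la}_c)$ begins in degree 2, with $H^2=\operatorname{Hom}(M,\widetilde H_c^{2,\rm la})$. A Galois-equivariant map from $V$ to this group therefore lifts uniquely to a map from $V[-2]$ to the complex. We use these lifts without comment. Their uniqueness makes them functorial.

### 3.2. Overconvergent eigenclasses

Put $\mathcal O_p=\mathcal O_F\otimes\mathbb Z_p$. For $k'\in\mathbb Z^2$, let $\mathcal A_{k'}$ be the space of locally analytic functions $f$ on $\mathcal O_p$. The Iwahori subgroup $I$ acts by identifying $f$ with $e^{k'}f(e'/e)$. Thus $W_1\otimes W_2$ is a space of polynomials in $\mathcal A_k$, where $k=(k_1,k_2)$.

Overconvergent cohomology is $R\operatorname{Hom}_I(\mathcal A_{k'},\widetilde{R\Gamma}{}_c^{\rm la})$. We use its slope decompositions in families, its BGG resolution, and the classicality of small-slope classes [Urb].

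**Proposition 3.3.** *Let $k_1'\equiv k_2'\bmod 2$ and $|k_1'+1|\ne|k_2'+1|$. Suppose that a finite-slope eigensystem with absolutely irreducible Asai representation $V'$ occurs in weight $k'$. Then it deforms over a smooth affinoid curve $(\mathcal C,y_0)$, in which classical points of arbitrarily large weights are dense. Moreover, there are:*

- *a rank 4 Galois representation $\mathbb V$ over $\mathcal C$ with fibre $V'$ at $y_0$;*
- *a map from $\mathbb V$ to the eigenspace in $H^2$, non-zero at $y_0$;*
- *a period $\boldsymbol\xi\in(\mathbb V\,\widehat\otimes\,B^+_{\rm cris})^{G_{\mathbb Q_p},\,\varphi=U_p}$, non-zero at $y_0$.*

*Proof.* There is no cohomology in degrees $\le1$, by Note 3.2. The finite-slope cohomology in degrees $\ge3$ is dual to part of $H^{\le1}(Y_G,\mathcal A_{k'})=H^{\le1}(I,\mathcal A_{k'}\widehat\otimes\widetilde H^0)$. This vanishes, because $\Omega_1-\Omega_2$ is a non-zero scalar on $\mathcal A_{k'}$.

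So the slope parts of $H^2$ are projective over the line of weights $k'+(a,a)$, near $a=0$. Normalise a component of the resulting eigencurve through our point, and take the saturated eigenmodule. Classical points are dense, so by [BL] this module satisfies the Cayley–Hamilton identity for the Asai pseudocharacter. After shrinking, it is a sum of copies of a rank 4 representation $\mathbb V$ [Che, Theorem 2.22].

At classical points of large weight, $U_p$ is a crystalline eigenvalue, one Hodge degree is 0, and the others are large. Kisin's theorem on the interpolation of periods ([Kis, Corollary 5.16], [BC, Theorem 3.3.3]) gives a non-zero $\boldsymbol\xi$. Divide it by a power of a uniformiser at $y_0$. ∎

**Corollary 3.4.** *At every tame level, the overconvergent cohomology of weight $k$ localised at $(\Pi,\alpha)$ is classical.*

*Proof.* Otherwise, by the BGG resolution, the eigensystem occurs in a weight where one or both $k_i$ are replaced by $-2-k_i$. There its Asai representation is $V(i)$ and its $U_p$-eigenvalue is $\alpha p^{-i}$, for some $i\in\{k_2+1,k_1+1,w\}$. Proposition 3.3 then gives $\xi_\alpha\in\operatorname{Fil}^iD$, a contradiction. ∎

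Applying Proposition 3.3 in weight $k$ gives $\Psi:V\otimes\mathcal A_k\to\widetilde H_c^{2,\rm la}$, which is non-zero on $W_1\otimes W_2$. By Assumption 1.1(a) we may take $\boldsymbol\xi(y_0)=\xi_\alpha$. The $U_p$-relation extends $\Psi$ to compactly supported functions on $F_p$, with
$$n(x)\Psi(f)=\Psi(f(\cdot-x)),\qquad \operatorname{diag}(p,1)\Psi(f)=\alpha\,\Psi(f(\cdot/p)).\tag{3.1}$$

For totally positive $\gamma\in F$, the matrix $\operatorname{diag}(\gamma,1)$ normalises $G$ and acts on the tower by rescaling polarisations. A *translate* of $\Psi$ is a linear combination of $G(\mathbb A_f^p)$-translates of its transport under such a matrix. Translates satisfy (3.1) and deform over $\mathcal C$.

## 4. Euler system classes

### 4.1. The Eisenstein functional

Fix a split prime $q\in S$, prime to $p\mathfrak N$, at which the two local components of $\Pi$ are not twists of each other. It exists because the adjoint Galois representations of $\Pi$ and its conjugate have different Hodge–Tate weights.

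From now on $\Phi=\Phi_q\otimes\Phi^{pq}$ denotes a Schwartz function on $(\mathbb A_f^p)^2$ with $\int\Phi_q=0$. Put $\Phi_N=\Phi\otimes p^{2N}\operatorname{ch}(e+p^N\mathbb Z_p^2)$. Let $g_{\Phi_N}$ be the associated Siegel unit, which depends $H(\mathbb A_f)$-equivariantly on the Schwartz function [LSZ]. For a finite-level class $x\in H^1_c(Y_H)$, put
$$\operatorname{Eis}_\Phi(x)=\operatorname{vol}(K)\int_{Y_H(K)}x\cup[g_{\Phi_N}],$$
with $N$ large and $K$ small. This is independent of $N$ and $K$.

**Lemma 4.1.** *Let $P_0\subset P(\mathbb Z_p)$ be open. Then $R\Gamma(P_0,\widetilde{R\Gamma}_c(Y_H))$ is concentrated in degree 1, and $\operatorname{Eis}_\Phi$ extends to a bounded Galois-invariant functional on it.*

*Suppose that at a prime $\ell\notin S$ we use $\operatorname{ch}(e+\ell^2\mathbb Z_\ell^2)$, and a level $K_\ell$ stabilising it. Then $\operatorname{vol}(K_\ell)^{-1}\operatorname{Eis}_\Phi$ is bounded independently of $\ell$, on each geometric component.*

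*Proof.* With torsion coefficients, the complex is the colimit over the levels $K_N=P_0K(p^N)$. The groups $H^2_c$ die in this colimit. As $p^{2N}\operatorname{vol}(K_N)$ is eventually constant, it remains to bound the denominators of Kummer classes of products $\prod_y g_{x+y}^{n_y}$. Here $y$ runs through points of order dividing a fixed $q^a$, and $\sum n_y=0$.

Let $\sigma\in\mathrm{SL}_2(\mathbb Z)$ fix $x$ and all $y$ modulo $\mathbb Z^2$. By the transformation law of Klein forms [KuL, Chapter 2], $\sigma$ multiplies $g_x^{12}$ by $\exp(\pm12\pi i\,Q(x))$, where $Q(x)=x\wedge x\sigma$. Now
$$Q(x+y)-Q(x)=Q(y)+y\wedge(x\sigma-x\sigma^{-1})\in q^{-a}\mathbb Z.$$
So the $12q^a$-th power of the product is invariant. ∎

### 4.2. The classes

Put $\mathsf y(x)=\operatorname{Tr}(x/\sqrt\Delta)$, with $\sqrt\Delta$ positive at the second real place. This maps $\mathcal O_p$ onto $\mathbb Z_p$ with kernel $\mathbb Z_p$. Let $f_\kappa$ be $\kappa\circ\mathsf y$ on $\mathcal O_p\cap\mathsf y^{-1}(\mathbb Z_p^\times)$, extended by zero. For any translate $\Psi$, the vector $\kappa(\tau)^{-1}\Psi(f_\kappa)$ is $P(\mathbb Z_p)$-invariant.

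**Definition 4.2.** Let $z(\Psi,\Phi)\in\mathbf H^1\otimes_\Lambda\mathcal O(\mathcal W)$ be the class given, for the universal $\kappa$, by
$$V(\kappa)[-2]\xrightarrow{\kappa(\tau)^{-1}\Psi(f_\kappa)}R\Gamma(P(\mathbb Z_p),\widetilde{R\Gamma}_c)\xrightarrow{\operatorname{Eis}_\Phi\circ\iota^*}L[-1].$$

Let $\mathcal W_N$ be the part of $\mathcal W$ of radius $p^{-1/p^N}$. Over it, $f_\kappa$ is integral and analytic on cosets of $p^{N+O(1)}\mathcal O_p$. Each application of $U_p$ is integral and extends a class to functions analytic on cosets one step smaller. Since $\Psi=\alpha^{-N}U_p^N\Psi$, the class $\alpha^Nz(\Psi,\Phi)$ is integral over $\mathcal W_N$, up to a fixed constant. Hence its coordinates in a $\Lambda$-basis of $\mathbf H^1$ (on each component) satisfy
$$\|z(\Psi,\Phi)\|_{\mathcal W_N}=O(|\alpha|^{-N}).\tag{4.1}$$

## 5. Classes in coherent cohomology

### 5.1. A local computation

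Let $\mathcal X$ be a toroidal compactification of $Y_G$ over $L$, at infinite level at $p$, with boundary $\partial$. A coherent sheaf on $\mathcal X$ means the colimit over finite levels. Our cohomology groups are unchanged by refining the cone decomposition, so they carry the usual Hecke actions.

Let $\widehat{\mathcal I}\subset\widehat{\mathcal O}$ and $\mathbb I\subset\mathbb B^+_{\rm dR}$ be the pro-Kummer-étale ideal sheaves of $\partial$. The graded pieces of $\mathbb I$ are the $\widehat{\mathcal I}(i)$. By the primitive comparison theorem [LLiZ], the geometric cohomology of $\mathbb I/\operatorname{Fil}^b$ is $\widetilde{R\Gamma}_c\widehat\otimes B^+_{\rm dR}/\operatorname{Fil}^b$.

Let $\mathcal H_i$ be the two summands of the relative de Rham cohomology, and put $\omega_i^{-1}=\mathcal H_i/\operatorname{Fil}^1$. The Hodge–Tate map sends $e,e'$ to sections $a_i,b_i$ of $\omega_i\otimes\widehat{\mathcal O}$ with no common zero. Put $Z=\{a_2=0\}$ and $U=\mathcal X-Z$.

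**Lemma 5.1.** *The derived locally analytic vectors of $\widehat{\mathcal I}$ form a single sheaf $\mathcal I^{\rm la}$. Trivialise the $\omega_i$ locally, and put $y=(a_1,b_1,a_2,b_2)$. Then germs of $\mathcal I^{\rm la}$ are the convergent series $\sum f_J(y-y_0)^J$, where $f_J\in\mathcal O(-\partial)$ and $y_0$ is a close finite-level approximation to $y$. A coordinate vanishing at the point may be approximated by 0.*

*Proof.* Over $\mathbb C_p$ we use three results of [RC, §§6.2 and 7.2], in their compactly supported form:

- higher locally analytic vectors vanish locally;
- the tautological nilpotent subalgebra $\mathfrak n^0\subset\mathcal O\otimes\mathfrak g$ acts by zero;
- there is an arithmetic Sen operator, given by a section $-\theta_\mu$ of $(\mathcal O\otimes\mathfrak g)/\mathfrak n^0$.

Through $\tau$, the Sen module is a semilinear module over the locally analytic functions on the cyclotomic Galois group. So it has no higher cohomology for that group. Thus over $L$ we obtain a sheaf, killed by $\mathfrak n^0$ and $\theta_\mu$.

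These span the annihilator of $y$, which has rank $7-4=3$. So the action of $\mathfrak g$ defines commuting derivations $\partial/\partial y$. They are bounded on analytic vectors of a fixed small radius. The analytic norm of $y-y_0$ can be made arbitrarily small by shrinking the neighbourhood and the group. Taylor's formula $f_J=\sum_{J'}(y_0-y)^{J'}\partial^{J+J'}f/(J!\,J'!)$ then gives the expansion, as in [Pan, §4.3]. ∎

In particular, the Poincaré lemma holds on stalks for the variables $y$.

Let $\mathfrak q\subset\mathfrak g$ be the stabiliser of the line $Le\subset\mathrm{St}_2$, acting on it by the character $\varepsilon$. Let $M=U(\mathfrak g)\otimes_{\mathfrak q}\varepsilon^{-1}$. For an equivariant sheaf $\mathcal F$, put $\mathcal R(\mathcal F)=R\operatorname{Hom}_{\mathfrak g}(M,\mathcal F^{R\rm la})$, a complex on $|\mathcal X|$.

**Proposition 5.2.** *Let $\mathcal V$ be a finite-level vector bundle and $k\ge0$. Put*
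$$\mathcal F=(\operatorname{Sym}^k\mathrm{St}_1)^*\otimes\mathcal V\otimes\widehat{\mathcal I},\qquad \mathcal N=\omega_1^{-k}\otimes\omega_2\otimes\mathcal V(-\partial).$$
*Then $\mathcal R(\mathcal F(i))=0$ unless $i\in\{0,k+1\}$. The cohomology sheaves of $\mathcal R(\mathcal F)$ are $\mathcal N_U,\mathcal N,\mathcal N_Z$ in degrees $0,1,2$, where a subscript means restriction followed by extension by zero.*

*The same holds on the modular curve, with $k=0$ and only $i=0$. For $k=0$ the identifications commute with $\iota^*$.*

*Proof.* The first $\mathfrak{sl}_2$ acts transitively in the variables $(a_1,b_1)$, with one-dimensional nilpotent stabiliser. By the Poincaré lemma, its cohomology consists of series in $(a,b)=(a_2,b_2)$. They are tensored with $\omega_1^{-k}$ in degree 0, and with $\omega_1^{k+2}\nu^{-k-1}$ in degree 1. Through $\tau$, a Tate twist $(i)$ is a twist by $\nu^i$.

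It remains to compute the cohomology of the Borel subalgebra spanned by
$$E=a\partial_b,\qquad A=a\partial_a+1+i,\qquad B=b\partial_b+i.$$
The kernel of $E$ consists of series in $a$, and $B$ acts on it by $i$. The cokernel of $E$ is supported on $Z$ and consists of series in $b$. On the corresponding $H^1$, the elements $A$ and $B$ act by $i$ and $b\partial_b+1+i$. So everything vanishes unless $i=0$.

For $i=0$, the operators $\partial_aa$ and $\partial_bb$ are surjective. Their kernels are spanned by $a^{-1}$ on $U$ and by $b^{-1}$ along $Z$. This gives degrees 0 and 2.

In degree 1, send a section $s$ of $\mathcal N$ to the cocycle $sa^{-1}\operatorname{tr}$ where $a\ne0$; here $\operatorname{tr}A=\operatorname{tr}B=1$. Where $b\neq0$, send it to the cocycle $E\mapsto-sb^{-1}$, $A,B\mapsto0$. On the overlap these differ by the coboundary of $sa^{-1}\log(ab)$, for a local branch of the logarithm. So they glue, and the resulting map is an isomorphism on stalks. These formulae commute with $\iota^*$. ∎

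Call a class in $H^2(\mathcal X,\mathcal R(\mathcal F))$ *locally trivial* if its image in $H^0(Z,\mathcal N)$ is zero. Such a class has a well-defined image in $H^1(\mathcal X,\mathcal N)$. The modular curve has cohomological dimension 1, so there the locally trivial classes are identified with $H^1(\mathcal N)$.

### 5.2. De Rham lattices

Fix a critical $j$, and put
$$r=\min(j-k_2-1,\,k_1-j),\qquad n=k_2+1+2r,\qquad t=k_1-n-1\ge0.$$
Let $\mathsf P=W_1\otimes\operatorname{Sym}^n\mathrm{St}_2\otimes M$. Its second factor has a Verma flag with highest weights $n-1,n-3,\dots,-n-1$. So $\Omega_1-\Omega_2$ is invertible on $\mathsf P$.

The weight $k_2$ occurs in this flag. Polynomials in $x_2$ form the dual Verma module of weight $k_2$, whose socle is $W_2$. So there is a map $\pi:\mathsf P\to\mathcal A_k\otimes\nu^r$, with polynomial values, whose image contains $W_1\otimes W_2$.

The de Rham comparison gives lattices $\mathbb M_i\subset\mathrm{St}_i^*\otimes\mathbb B^+_{\rm dR}$ with $\mathbb M_i/\operatorname{Fil}^1=\mathcal H_i\otimes\widehat{\mathcal O}$. Explicitly, $\mathbb M_i$ is the preimage of the Hodge–Tate line $\omega_i^{-1}$ [RC, §2.2]. Define $\mathbb L_0\subset\mathbb L\subset\mathbb M$ by
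$$\mathbb L_0=\operatorname{Sym}^{k_1}\mathbb M_1\otimes\operatorname{Sym}^n\mathbb M_2\otimes\mathbb I,\quad \mathbb L=W_1^*\otimes\operatorname{Sym}^n\mathbb M_2\otimes\mathbb I,\quad \mathbb M=W_1^*\otimes\operatorname{Sym}^n\mathrm{St}_2^*\otimes\mathbb I.$$
Each has the filtration by powers of $\operatorname{Fil}^1\mathbb B_{\rm dR}^+$. When applying $\mathcal R$, we divide by a very deep step, whose choice is immaterial by Proposition 5.2.

The same proposition shows that $\mathcal R$ of each lattice is unchanged on enlarging it to $\operatorname{Fil}^{-b}$. The three filtrations are cofinal, so $\mathcal R(\mathbb L_0)\cong\mathcal R(\mathbb L)\cong\mathcal R(\mathbb M)$.

Let $f$ be locally constant with compact support on $F_p$, and let $\xi\in D$. By Note 3.2, the Galois-invariant homomorphism $y\mapsto\tau^r\Psi(\xi\otimes f\pi(y))$ on $\mathsf P$ defines a class
$$c=c(\Psi,f,\xi)\in H^2(\mathcal X,\mathcal R(\mathbb M)).$$
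Here $\tau$ is viewed in $\operatorname{Fil}^1\mathbb B^+_{\rm dR}$. Put $\mathcal N_0=\operatorname{Sym}^{k_1}\mathcal H_1\otimes\operatorname{Sym}^n\mathcal H_2\otimes\omega_2(-\partial)$.

**Proposition 5.3.** *The image of $c$ in $H^2(\mathcal R(\mathbb L_0/\operatorname{Fil}^1))$ is locally trivial, so it defines $\eta(\Psi,f,\xi)\in H^1(\mathcal X,\mathcal N_0)$.*

*If $\xi\in\operatorname{Fil}^1D-\operatorname{Fil}^{k_1+1}D$ and $\Psi$ is non-zero on $f\cdot(W_1\otimes W_2)$, then $\eta(\Psi,f,\xi)\ne0$.*

*Proof.* Let $\mathcal N=\omega_1^{-k_1}\otimes\operatorname{Sym}^n\mathcal H_2\otimes\omega_2(-\partial)$, with its Hodge filtration. For $0\le i\le n$, exactly one Hodge–Tate graded piece of $\operatorname{Sym}^n\mathrm{St}_2^*$ contributes to $\mathcal R(\operatorname{gr}^i\mathbb M)$. This complex is therefore as in Proposition 5.2, with the sheaf $\operatorname{gr}^i\mathcal N$.

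Its $H^1$ vanishes by Note 3.2, so $H^1(\mathcal X,(\operatorname{gr}^i\mathcal N)_U)=0$. There are no cusp forms of first weight $-k_1$. Hence $H^0(Z,\operatorname{gr}^i\mathcal N)=0$, and so $H^0(Z,\mathcal N)=0$.

Since $\operatorname{Fil}^{k_1+1}\mathbb L\subset\operatorname{Fil}^1\mathbb L_0$, the map to $\mathcal R(\mathbb L_0/\operatorname{Fil}^1)$ factors through
$$\mathcal R(\mathbb L_0/\operatorname{Fil}^{k_1+1}\mathbb L)\cong\mathcal R(\mathbb L/\operatorname{Fil}^{k_1+1})\cong\mathcal R(\mathbb L/\operatorname{Fil}^1).$$
Every class in $H^2$ of the last complex is locally trivial. This proves the first claim.

For the second, put $i=k_2+1+r$. Then $c$ comes from $\mathcal R(\operatorname{Fil}^i\mathbb M)$. This equals $\mathcal R(\mathbb L\cap\operatorname{Fil}^i\mathbb M)$, because the quotient involves only negative Tate twists. The intersection maps onto the $i$-th Hodge step of $\mathbb L/\operatorname{Fil}^1\mathbb L$. So the image of $\eta$ in $H^1(\mathcal N)$ lifts to $H^1(\operatorname{Fil}^i\mathcal N)$, which injects into $H^1(\mathcal N)$.

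Suppose $\eta=0$. Then the image $\bar c\in H^2(\mathcal R(\operatorname{gr}^i\mathbb M))$ has zero component in $H^1(\operatorname{gr}^i\mathcal N)$. So it comes from $H^2$ of the sheaf $\operatorname{Hom}_{\mathfrak g}(\mathsf P,\mathcal I^{\rm la}(i))$.

The values of a local section of this sheaf are killed by a power of $a\partial_b$. They are homogeneous in $(a,b)$ of degree $n-1-2i=-k_2-2$. So they are $a^{-k_2-2}$ times polynomials in $b/a$, and have second weights at most $-k_2-2$.

Hence $\bar c$, as a homomorphism on $\mathsf P$, kills all vectors of second weight $k_2$. But $\xi$ has non-zero image in $\operatorname{gr}^{k_2+1}D$, and $\Psi$ is non-zero on the highest vector of $f\cdot(W_1\otimes W_2)$. This is a contradiction. ∎

The construction of $\eta$ is functorial. It therefore respects the translations of §3.2 and the relations (3.1), up to non-zero normalising scalars. For $\operatorname{diag}(p,1)$ the scalar is a power of $p$.

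## 6. An explicit reciprocity law

### 6.1. The period of the Eisenstein functional

The Clebsch–Gordan map embeds $\mathsf P_H=\operatorname{Sym}^{t+1}\mathrm{St}\otimes\nu^n\otimes M$ in $\mathsf P$. Let $y_0$ be its highest vector, and let $\mathsf Y\in\mathfrak h$ be the lowering operator. Put $d=0$ if $j<w/2$, and $d=t+1$ otherwise.

Then $y=\mathsf Y^dy_0$ is a Borel eigenvector of character $\varepsilon^m\nu^{j+r}$, where $m=k_1+k_2-2j$. The only polynomials with this property are the multiples of $\mathsf y^j$. So $\pi(y)=C_j\mathsf y^j$ for a constant $C_j$.

Contraction maps $\iota^*\mathbb L_0$ to the analogous lattice on the modular curve $\mathcal X_H$. It maps $\iota^*\mathcal N_0$ to $\mathcal N_H=\operatorname{Sym}^{t+1}\mathcal H\otimes\omega(-\partial)$.

Evaluate at $y$, multiply by $\tau^{-j-r}$, and apply $\operatorname{Eis}_\Phi$. On locally trivial classes this gives
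$$\operatorname{per}:H^1(\mathcal X_H,\mathcal N_H)\to H^1(G_L,B_{\rm dR}(-j-r))=L.$$
Since $f_{j+\chi}=\mathsf y^jf_\chi$, Definition 4.2 and Proposition 5.2 give
$$C_j\cdot\exp^*\!\big(z(\Psi,\Phi)(j+\chi)\big)(\xi)=\pm\operatorname{per}\big(\chi(\tau)^{-1}\iota^*\eta(\Psi,f_\chi,\xi)\big).\tag{6.1}$$

Consider the Eisenstein series
$$E_{\Phi_N}(z,s)=\Gamma(s+1+\tfrac t2)\sum_{(u,v)\in\mathbb Q^2-0}\frac{\Phi_N(u,v)}{(uz+v)^{t+2}}\left(\frac{\operatorname{Im}z}{|uz+v|^2}\right)^{s-1-t/2},$$
extended to all components by $H(\widehat{\mathbb Z})$-equivariance. Put $s_j=1+j-w/2$, which is $-t/2$ or $1+t/2$.

At $s=s_j$ the series is holomorphic, since $\Phi_N(0)=\int\Phi_N=0$. Let $\widehat\Phi_N$ be the Fourier transform in the second variable. By [Kat, §3], the coefficient of $q^\lambda$ for $\lambda>0$ is a fixed non-zero multiple of
$$\lambda^d\sum_{uu'=\lambda}|u|\,u^m\,\widehat\Phi_N(u,u').\tag{6.2}$$

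**Proposition 6.1.** *At level $K=K^pK(p^N)$, the functional $\operatorname{per}$ is the Serre duality pairing with $\operatorname{vol}(K)E_{\Phi_N}(\cdot,s_j)$, through $\mathcal N_H\to\omega^{-t}(-\partial)$. This holds up to a non-zero constant depending only on $j$ and the weights.*

*Proof.* By Serre duality and the $q$-expansion principle, it suffices to test on principal parts at one cusp of each component. Use $H(\widehat{\mathbb Z})$ to make it the standard cusp. Points of the Tate module of the Tate curve are then $x=(q^\flat)^u\epsilon^v$, with $\epsilon$ a system of roots of unity. Choose the cusp so that $u(e)$ is a unit. A small disc about it then lies in $U$.

A section $s$ of $\mathcal N_H$ on a circle around the cusp gives, by Mayer–Vietoris, a class in $H^1(\mathcal X_H,(\mathcal N_H)_U)$. Its cup product with $\operatorname{tr}$ is the locally trivial class attached to the principal part of $s$. The coboundary of $\log\tau$ identifies $\operatorname{tr}$ with $\log\chi_{\rm cyc}$. So $\operatorname{per}(s)$ is, up to sign, the value in $B_{\rm dR}^{G_L}$ of our functional on this Mayer–Vietoris class.

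Let $\bar s\in\omega^{-t}$ be the image of $s$. The value of $s$ at $y_0$, untwisted by $\tau^n$, is a Borel eigenfunction in $\mathbb B_{\rm dR}^{+,\rm la}$ lifting $\bar sa^t$. Such a lift is unique, since $B$ acts by $i$ on the $E$-invariants of the $i$-th graded piece. In particular $\operatorname{per}(s)$ depends only on $\bar s$.

Take $\bar s=q^{-\lambda}(dT/T)^{-t}$, and put $\mathbf t=\log[\epsilon]$. The Hodge–Tate map is $x\mapsto\pm u\,dT/T$. So the lift is the value at $x=e$ of
$$u^t\,[q^\flat]^{-\lambda}\exp(-\lambda\mathbf t\,v/u).$$
Indeed, this expression is independent of $\epsilon$ and of the chosen roots of the local parameter, and it is homogeneous of degree $t$ in $x$.

On such functions $\mathsf Y^d$ acts as $\pm u^{-d}\partial_v^d$, times the determinant twist. Thus the value at $y$ has leading term $\pm\lambda^d\mathbf t^du^mq^{-\lambda}$. Only the leading term matters, since the result is Galois-invariant.

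It remains to apply $\operatorname{Eis}_\Phi$ to the class of $h(u)q^{-\lambda}$, with $h(u)=u^m$. First let $h$ be locally constant. The class then comes from $H^1(\mathcal O(-\partial))$ at finite level. Under the Hodge–Tate comparison, pairing it with a Kummer class $[g]$ is Serre duality with $d\log g$. So we obtain $\operatorname{vol}(K)\operatorname{Res}(q^{-\lambda}d\log g_{h\Phi_N})$. The product formula for Siegel units gives
$$d\log g_{h\Phi_N}=\Big(\text{const}-\sum_{uu'>0}|u|\,h(u)\,\widehat\Phi_N(u,u')\,q^{uu'}\Big)\frac{dq}q.$$

For $\lambda>0$ both sides are continuous in $h$. Taking $h=u^m$ gives (6.2). Finally, a form of positive weight is determined by its non-constant coefficients. ∎

### 6.2. The zeta integral

Let $\chi$ have conductor $p^c$ and Gauss sum $G(\chi)$. Put
$$\mathcal E(j,\chi)=(p^j/\alpha)^cG(\chi)\quad(c>0),\qquad \mathcal E(j,1)=\frac{1-p^j/\alpha}{1-\alpha/p^{1+j}}.$$
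In formulae involving $\mathcal E$, we exclude $\chi=1$ if $\alpha=p^{w/2}$. Then $\mathcal E$ is always finite and non-zero.

**Theorem 6.2.** *Fix a critical $j_0$. There are a finite sum $z$ of classes $z(\Psi,\Phi)$, and linear forms $\mu_j$ on $D$ with $\mu_{j_0}\ne0$, such that for all critical $j$ and all $\chi$,*
$$\exp^*z(j+\chi)=\mathcal E(j,\chi)\,L^{(p)}(V(\chi),1+j)\,\mu_j.$$

*Proof.* **Step 1: passage to cusp forms.** The class $\eta$ has the Hecke eigenvalues of $\Pi$, up to a norm twist. Cusp forms on $G$ are restrictions of forms on $\mathrm{GL}_2/F$. By [Ram, Theorem 4.1.2], those with our eigenvalues come from twists of $\Pi$ having the same Asai representation.

The graded pieces of $\mathcal N_0$ have first weight at most $k_1$. By [Har], only the piece of weight $(-k_1,k_2+2)$ contributes to this eigenspace in $H^1$. Its classes correspond to cusp forms $\phi$ which are antiholomorphic in $z_1$ and holomorphic in $z_2$.

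Let $\delta_2$ be the Maass–Shimura operator in $z_2$. The nearly holomorphic form $\delta_2^r\phi$ is the $\omega_2^{n+1}$-component of a $z_2$-holomorphic section of $\operatorname{Sym}^n\mathcal H_2\otimes\omega_2$. Tensoring this section with $\bar\omega_1^{k_1}d\bar z_1$ gives a Dolbeault class in $H^1(\mathcal N_0)$. Its component of weight $(-k_1,k_2+2)$ is a non-zero multiple of $\phi$. So $\eta$ has this form, for a unique $\phi=\phi(\Psi,f,\xi)$.

Contraction against $\bar\omega^{k_1}$ extracts $\delta_2^r\phi$. By Proposition 6.1, the right side of (6.1) is thus a fixed non-zero multiple of the Rankin–Selberg integral
$$\int_{Y_H}\chi(\tau)^{-1}\,\iota^*(\delta_2^r\phi)\,E_{\Phi_N}(\cdot,s_j)\,(\operatorname{Im}z)^{k_1+2}\,d\mu,\qquad N\gg0.$$

**Step 2: Whittaker functions.** Take Whittaker functions for the character $\psi\circ\mathsf y$, with $\psi$ the standard additive character. By (3.1), the finite Whittaker function of $\phi(\Psi,f,\xi)$ at $\operatorname{diag}(x,1)g^p$, for $x\in\mathbb Q_p^\times$, has the form
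$$(\alpha p^{-w/2-1})^{v_p(x)}\,\widehat f(x)\,W_{j,\xi,\Psi}(g^p),\qquad \widehat f(x)=\int_{F_p}f\cdot\psi(x\mathsf y).$$
The power of $p$ is forced, because the non-zero $U_p$-eigenvalues of the unitary $\Pi$ have absolute value $p$.

For $j=j_0$, Proposition 5.3 gives a non-zero $\phi$. By weak approximation, some tame translate of it has a non-zero Fourier coefficient on the identity component. A suitable $\operatorname{diag}(\gamma,1)$ moves the index of that coefficient to $1/\sqrt\Delta$. So $W_{j_0,\xi,\Psi}\ne0$ for some translate $\Psi$.

The tame translates of $\Psi$ span a semisimple representation, by Corollary 3.4. Choose an irreducible summand $\mathscr V$ on which $W_{j_0,\xi}\ne0$. After replacing $\Pi$ by one of the above twists, the Whittaker model $\Psi\mapsto W_\Psi$ of $\mathscr V$ consists of the restrictions to $G$ of the Whittaker functions of $\Pi_f^p$. By uniqueness of Whittaker models, $W_{j,\xi,\Psi}=\mu'_j(\xi)W_\Psi$ on $\mathscr V$, with $\mu'_{j_0}\ne0$.

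**Step 3: local factors.** We unfold the integral as usual [Asa]. At infinity, the binomial expansion of $\delta^r$ and Vandermonde's identity give
$$\int_0^\infty e^{-2\pi y}\,(\delta^r_{k_2+2}e^{2\pi iz})(iy)\,y^{j+1+r}\frac{dy}y=\frac{j!}{(4\pi)^{j+1+r}}\prod_{i=1}^r(j-k_2-i)\ne0.$$

At $p$ we get a fixed multiple of the Mellin transform
$$\sum_{v\in\mathbb Z}(\alpha/p^{1+j})^v\int_{\mathbb Z_p^\times}\widehat f_\chi(p^vx)\,\chi(x)\,d^\times x.$$
For $c>0$ only $v=-c$ contributes, with inner integral $p^{-c}G(\chi)$. For $\chi=1$ the inner integral is $1-1/p$ if $v\ge0$, is $-1/p$ if $v=-1$, and is zero otherwise. In both cases the sum is $\mathcal E(j,\chi)$, by analytic continuation in $s$ if necessary.

At a finite place $v\neq p$, the local integrals divided by the Asai $L$-factor span $\mathbb C[v^{\pm s}]$ ([Jac] at split places, [Mat] otherwise). At $q$ this remains true under our restriction $\int\Phi_q=0$. Otherwise the restricted integrals would have a common zero $s_0$. At $s_0$ the normalised integral would be $\int\Phi_q$ times a non-zero $H$-equivariant form on $\Pi_q$, contrary to the choice of $q$.

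So we can choose a finite sum of data $(\Psi,\Phi)$, with $\Psi\in\mathscr V$, giving exactly the $L$-factor at every $v\ne p$. For $j=j_0$ and $\chi\neq1$, the right side of (6.1) is then non-zero. Since $j_0$ was arbitrary, every $C_j$ is non-zero. The formula follows. ∎

### 6.3. The norm relation

Enlarge $S$ so that all the data are unramified outside it. Let $\ell\notin S$ be split in $F$. Let $K_1\subset H(\mathbb Z_\ell)$ fix $e$ modulo $\ell^2$, and let $K_\ell\subset K_1$ be the subgroup where $\det\equiv1\bmod\ell$.

In the data defining $z$, replace $\Phi_\ell$ by $\operatorname{ch}(e+\ell^2\mathbb Z_\ell^2)$. Replace $\Psi$ by $(1-n_\ell)\Psi$, where $n_\ell=(1,n(1/\ell))$. Both are $K_\ell$-invariant.

At level $K_\ell$ the modular curve maps to $\operatorname{Spec}\mathbb Q(\mu_\ell)$. Applying $\operatorname{vol}(K_\ell)^{-1}\operatorname{Eis}$ fibre by fibre gives a class $z_\ell$ over $\mathbb Q(\mu_\ell)$. By Lemma 4.1, its denominator on each $\mathcal W_N$ is bounded independently of $\ell$.

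**Proposition 6.3.** *We have $\operatorname{cores}z_\ell=\ell\,L_\ell(V(\kappa),1)^{-1}z$.*

*Proof.* It suffices to check this at the dense set of $\kappa$ where the $L$-factor is finite. Both $z$ and the local zeta integral are $H(\mathbb Q_\ell)$-equivariant forms on $\Pi_\ell\otimes\mathcal S(\mathbb Q_\ell^2)$, for the same character. Such forms are unique up to scalars at these $\kappa$. To see this, filter $\mathcal S$ by support at the origin and $\Pi_\ell$ by its Kirillov models, as in [Jac, §14]. Every piece except the open one requires a pole of the $L$-factor.

The spherical data give $L_\ell(V(\kappa),1)$. The new data give
$$\operatorname{vol}(K_1)\int_{\mathbb Z_\ell^\times}(1-\psi(x/\ell))\,d^\times x=\ell\operatorname{vol}(K_\ell).\qquad∎$$

## 7. Localisation at $p$

No subrepresentation or quotient of $V|_{G_{\mathbb Q_p}}$ is a character of $\mathbb Z_p^\times$. By purity such a character would have Hodge degree $w/2$, which does not occur. So the local Iwasawa cohomology of $V^*$ is free and concentrated in degree 1.

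Let $\mathscr R$ be the Robba ring, and $\mathscr R^+$ the ring of functions on the open unit disc. By [KPX], the base change of this cohomology to $\mathcal O(\mathcal W)$ is $\mathbb D_{\rm rig}(V^*)^{\psi=1}$. Let $\mathcal L$ be the $\xi_\alpha$-component of Perrin-Riou's regulator:
$$\mathcal L(x)=\langle(1-\varphi)x,\xi_\alpha\rangle\in(\mathscr R^+)^{\psi=0}\cong\mathcal O(\mathcal W).$$
For a suitable system of roots of unity, and all $j\ge0$, we have [LZ1, Theorem B.5]
$$\mathcal L(x)(j+\chi)=j!\;\mathcal E(j,\chi)\,\exp^*(x(j+\chi))(\xi_\alpha).\tag{7.1}$$

**Lemma 7.1.** *For $x\in H^1_{\rm Iw}(\mathbb Q_p,V^*)$, the numbers $|\alpha|^N\|\mathcal L(x)\|_{\mathcal W_N}$ are bounded. They tend to 0 only if $\mathcal L(x)=0$.*

*Proof.* The Mellin transform preserves these growth conditions. So it suffices to prove the analogous claim for $\langle x',\xi_\alpha\rangle$, where $x'$ lies in the étale $\varphi$-module $\mathbb D^\dagger(V^*)$.

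Take a basis of a $\varphi$-stable lattice in any sub-$\varphi$-module. Let $g$ be its vector of pairings with $\xi_\alpha$. Then $\varphi(g)=\alpha Ag$, where $A$ and $A^{-1}$ are overconvergent and integral. Their norms on the circle of radius $\rho$ are at most $\rho^{-C}$ for $\rho$ near 1.

Since $|\varphi g|_{\rho^{1/p}}=|g|_\rho$, it follows that $|\alpha|^N|g|_{\rho^{1/p^N}}$ is bounded above and below by positive constants, unless $g=0$. Apply this first to the whole module. Then apply it to the sub-$\varphi$-module of elements whose pairing has strictly smaller growth. ∎

**Lemma 7.2.** *The map $\mathcal L$ is surjective at every point of $\mathcal W$, with two possible exceptions when $p$ is split and $\alpha=\alpha_1\alpha_2$:*

- *the point $\kappa=w/2$, if $\alpha_1\alpha_2=p^{w/2}$;*
- *the point $\kappa=w/2-1$, if $\beta_1\alpha_2=p^{w/2}$.*

*Proof.* Pairing with $\xi_\alpha$ maps $\mathbb D_{\rm rig}(V^*)$ onto a rank one module, because $\xi_\alpha\notin\operatorname{Fil}^1$. For that module, $1-\varphi$ maps the $\psi=1$ part onto $(\mathscr R^+)^{\psi=0}$, except at $\kappa=i$ when $\alpha=p^i$. By purity and Assumption 1.1(b), this gives only the first exception.

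The remaining obstruction at $\kappa$ lies in $H^2$ of the twisted kernel. By local duality [KPX], this vanishes unless $\kappa=j$ is an integer and $\operatorname{Fil}^{1+j}(D/\xi_\alpha)$ contains an eigenvector of eigenvalue $p^{1+j}$. Then $1+j=w/2$, and the corresponding eigenvector of $D$ lies in
$$\operatorname{Fil}^{k_1+1}D+L\xi_\alpha=\ker\big(D\to D_1/l_1\otimes D_2/\xi_2\big).$$

Let $\xi_i'$ be the other eigenvector of $D_i$. The vectors $\xi_1\otimes\xi_2'+c\,\xi_1'\otimes\xi_2$ are not in this kernel. The vector $\xi'_1\otimes\xi'_2$ is in it only if $\xi_1'\in l_1$, and then its slope is at least $k_1+1>w/2$. This leaves $\xi'_1\otimes\xi_2$, which is an eigenvector only for split $p$. ∎

**Proposition 7.3.** *We have $\mathcal L(z)=0$. If $p$ splits completely in a subfield of $\mathbb Q(\mu_\ell)$, then $\mathcal L$ kills every localisation above $p$ of the corestriction of $z_\ell$ to it.*

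*Proof.* Let $x$ be one of these local classes. Fix $j\ge0$ and $\chi\ne1$. Carrying out Definition 4.2 over the curve $\mathcal C$ of Proposition 3.3 deforms $x(j+\chi)$ to a class in $H^1(G_L,\mathbb V^*(-j))$. Pair this with $\boldsymbol\xi$ to get an element of
$$H^1\big(G_L,\mathcal O(\mathcal C)\,\widehat\otimes\,(B_{\rm dR}^+/\operatorname{Fil}^{j+1})(-j)\big)=\mathcal O(\mathcal C).$$

At a classical point with both weights at least $j$, the function $f_{j+\chi}$ is locally algebraic. The extension is then a subquotient of the cohomology of the pair $(Y_G,Y_H)$ at finite level, with algebraic coefficients. Using powers of the universal abelian scheme, it is de Rham [Bei]. So our function vanishes at a dense set of points.

Its value at $y_0$ is $\exp^*(x(j+\chi))(\xi_\alpha)$. By (7.1), $\mathcal L(x)$ vanishes at $j+\chi$ for all $j\ge0$ and $\chi\ne1$. It has finite logarithmic order, by (4.1) and Lemma 7.1, so it is zero. ∎

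## 8. The Euler system argument

Fix $\kappa_0\in\mathcal W(L)$. Put $W=V(\kappa_0)^*$ and $W'=W^*(1)$. Let $F_\infty$ be obtained from $F(\mu_{p^\infty})$ by adjoining all $p$-power roots of the primes in $S$. Let $\mathcal G\subset G_S$ be the subgroup acting trivially on $V$ and on $F(\mu_{p^\infty})$.

**Lemma 8.1.** *Some $g\in G_{F_\infty}$ has no eigenvalue 1 on $V$. Restriction to $\mathcal G$ is injective on $H^1(G_S,W)$ and on $H^1(G_S,W')$. Finally, $W\not\cong W'$.*

*Proof.* Let $\mathfrak G$ be the Lie algebra of the image of $G_{\mathbb Q}$ on $V(w/2)$. It is reductive and consists of trace-zero matrices. As a Galois module it has no constituent $\mathbb Q_p$, by Schur's lemma. It has no constituent $\mathbb Q_p(1)$, by weights. So the image of $G_{F_\infty}$ has the same Lie algebra.

By Sen's theorem $\mathfrak G\otimes\mathbb C_p$ contains the Sen operator, which is invertible. So $\mathfrak G$ contains an invertible element, and exponentiating a small multiple gives $g$. Thus $W$ and $W'$ are semisimple $\mathfrak G$-modules without invariants. They have no $\mathfrak G$-cohomology, and inflation–restriction gives the second claim.

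We have $V^*\cong V(w)\otimes\epsilon$, with $\epsilon$ a Dirichlet character unramified at $p$. Any self-twist of $V$ has finite order, and is unramified at $p$ because $V$ is crystalline. So $W\cong W'$ would force $\kappa_0(x)^2=x^{w-1}$. This fails at $x=-1$. ∎

Let $A=L[[x]]$ be the completed local ring of $\mathcal W$ at $\kappa_0$. A subscript $A$ denotes base change.

**Proposition 8.2.** *Suppose $\mathcal L$ is surjective at $\kappa_0$. Then $\mathbf H^2_A$ and $A/\mathcal L(\mathbf H^1_A)$ have finite lengths $d_2$ and $d_1$, and $z\in x^{d_1+d_2}\mathbf H^1_A$.*

*Proof.* **Step 1: the Selmer complex.** Let $C$ be the mapping fibre of
$$R\Gamma_{\rm Iw}(G_S,V^*)_A\xrightarrow{(\mathcal L,\ \mathrm{loc})}A[-1]\oplus\bigoplus_{v\in S}H^2_{\rm Iw}(\mathbb Q_v,V^*)_A[-2].$$
Then $H^1(C)=\ker\mathcal L$. This contains $z$, which is non-zero by Theorem 6.2. Also $H^2(C)$ is an extension of $\mathbf H^2_A$ by $A/\mathcal L(\mathbf H_A^1)$.

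By Poitou–Tate duality and the Euler characteristic formula, $C$ has a minimal model in degrees 1 and 2:
$$A^{m+1}\xrightarrow{B_0}A^m,\qquad B_0=(\operatorname{diag}(x^{a_i})\mid0),\qquad 1\le a_1\le\dots\le a_m\le\infty.$$
Moreover $H^1(C/x)\subset H^1(G_S,W)$ and $H^2(C/x)^*\subset H^1(G_S,W')$. These two subspaces are locally orthogonal at every place.

**Step 2: a tame deformation.** Rescale $x$ so that the universal character, $\mathcal L$, and a fixed multiple of $z$ and of all $z_\ell$ are defined over $\mathcal O[[x]]$, up to a constant factor in $\mathcal L$. Let $T$ be the corresponding lattice.

Take $g$ as in Lemma 8.1, and primes $\ell_n$ whose arithmetic Frobenii tend to $g$ in $G_S$. We may assume that $p^n\mid\ell_n-1$, and that the primes of $S$ are $p^n$-th powers modulo $\ell_n$. So there are surjections $\theta_n:\operatorname{Gal}(\mathbb Q(\mu_{\ell_n})/\mathbb Q)\to\mathbb Z/p^n$ which are locally trivial at $S$. Normalise them on tame inertia using a fixed generator of $\mathbb Z_p(1)$.

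The complexes $R\Gamma(G_{S\cup\ell_n},T[\mathbb Z/p^n])$ have minimal models of bounded rank. Consider these models together with the classes $z_{\ell_n}$, the localisation maps at $S$, and the inflation maps from $G_S$. Modulo each open ideal of $\mathcal O[[x,u]]=\varprojlim\mathcal O[[x]][\mathbb Z/p^n]$ there are finitely many possibilities. So a subsequence converges.

Pass to the limit, extend scalars to $R=L[[x,u]]$, and impose the local conditions of Step 1. The limiting contribution of $\ell_n$ is acyclic, because $g-1$ is invertible on $V$. We obtain a complex
$$R^{m+1}\xrightarrow{B}R^m,\qquad B=B_0+uB_1.$$
By Proposition 7.3, the limit of the classes is a vector $z_\infty\in\ker B$. By Proposition 6.3, its reduction modulo $u$ is a non-zero scalar multiple of $z$.

**Step 3: the matrix $\beta_g=B_1(0,0)$ can be chosen generic.** Up to sign, it is the Bockstein pairing on $H^1(C/x)\times H^2(C/x)^*$. Take cocycles $s$ and $b$ in these spaces. Their cup product is locally trivial, so $s\cup b=dc$ for a cochain $c$ on $G_S$ with values in $L(1)$.

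Clear fixed denominators and work modulo $p^n$. The Bockstein of $s$ is $\theta_n\cup s$, with its tautological trivialisation at $S$. To pair it with $b$, trivialise $b$ at $\ell_n$ by $b_0=(\mathrm{Fr}_{\ell_n}-1)^{-1}b(\mathrm{Fr}_{\ell_n})$. By associativity of cup products, the pairing is that of $\theta_n$ with $s\cup(b,b_0)$. The latter class comes from the unramified local cocycle $c+s\cup b_0$ at $\ell_n$. Local class field theory and passage to the limit give
$$\beta_g(s,b)=\pm\big(c(g)+\langle s(g),\,g(g-1)^{-1}b(g)\rangle\big).$$

Now replace $g$ by $g[\sigma,\sigma']$, with $\sigma,\sigma'\in\mathcal G$. This element still lies in $G_{F_\infty}$. Its action on $V$, and the values of $s$ and $b$ on it, are unchanged. The value of $c$ changes by
$$\pm\big(\langle s(\sigma),b(\sigma')\rangle-\langle s(\sigma'),b(\sigma)\rangle\big).$$

Bases of the two cohomology spaces define a map $\mathcal G\to W^{m+1}\oplus W'^{\,m}$. Its image spans the target, by irreducibility and Lemma 8.1. So the above changes span the whole space of matrices. The additive group they generate is Zariski dense, and hence so is the set of possible $\beta_g$.

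**Step 4: linear algebra.** Write $\beta_i$ for the rows of $\beta_g$. If $a_m=\infty$, the last row of $Bz_\infty=0$ shows that $\beta_m$ kills the leading $x$-coefficient of $z$. This fails for generic $\beta_g$. So all $a_i$ are finite, and $\sum a_i=d_1+d_2$.

We claim that the maximal minors of $B$ are coprime for generic $\beta_g$. A common prime factor gives a map from $R$ to a discrete valuation ring, over which $B$ has rank less than $m$. There $u\ne0$, since $B_0$ has rank $m$.

Put $a=v(u)/v(x)$. Divide row $i$ by whichever of $x^{a_i}$ and $u$ has smaller valuation, and reduce. With $e_i$ the standard row vectors, we get
$$e_i\ \ (a_i<a),\qquad c\,e_i+\beta_i\ \ (a_i=a),\qquad \beta_i\ \ (a_i>a),$$
for some scalar $c$. Independence of these rows for all $a$ and all $c\in\mathbb P^1$ is a Zariski open condition on $\beta_g$. It holds when $\beta_i=e_{i+1}$. This proves the claim.

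As $R$ is factorial, $\ker B$ is generated by the vector of signed maximal minors. Modulo $u$ this vector is $\pm x^{d_1+d_2}e_{m+1}$. The proposition follows. ∎

## 9. The zeta element and applications

### 9.1. Proof of Theorem A

Apply Proposition 8.2 at one point of each component of $\mathcal W$. It shows that $\mathbf H^2$ is torsion, and that $\mathcal L$ is non-zero on each component of $\mathbf H^1$. The local groups $H^2_{\rm Iw}$ are torsion, so $\mathbf H^1$ has rank 2. It is torsion-free because $V$ is absolutely irreducible. Since $\Lambda$ is a product of principal ideal domains, this proves (1).

Choose a basis $b_1,b_2$ of $\mathbf H^1$. Since $\mathcal L(z)=0$, there is a meromorphic function $\mathsf f$ on $\mathcal W$ with
$$z=\mathsf f\cdot\big(\mathcal L(b_1)b_2-\mathcal L(b_2)b_1\big).$$
The vector in brackets has order exactly $d_1$ at $\kappa_0$. So Proposition 8.2 says that $\mathsf f/\operatorname{char}\mathbf H^2$ is holomorphic, away from the exceptional point of Lemma 7.2 if there is one.

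**Boundedness.** Multiply $\mathsf f$ by a polynomial to clear its possible pole, and work on one component of $\mathcal W$. Choose $i$ with $\mathcal L(b_i)\neq0$ there. Supremum norms on discs are multiplicative, so (4.1) gives
$$\|\mathsf f\|_{\mathcal W_N}\cdot|\alpha|^N\|\mathcal L(b_i)\|_{\mathcal W_N}=O(1).$$
By Lemma 7.1, the second factor is bounded away from zero along a subsequence. The first factor increases with $N$, so it is bounded. Thus the original $\mathsf f$ lies in $\operatorname{Frac}\Lambda$. Put $\mathbf z=\mathsf f\,b_1\wedge b_2$.

**Interpolation.** Wherever $\mathsf f$ is regular, (7.1) gives
$$\exp^*z(j+\chi)=j!\;\mathcal E(j,\chi)\,\big(\exp^*\mathbf z(j+\chi)\big)(\xi_\alpha\wedge\,\cdot\,).$$
Compare this with Theorem 6.2. The factors $\mathcal E$ cancel, and we obtain the formula in (2), with $\omega_{j_0}\ne0$.

An element of $\operatorname{Frac}\Lambda$ is determined by its values at almost all the points $j+\chi$, for a fixed $j$. This gives uniqueness.

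For another critical $j$, repeat the construction with $j$ in place of $j_0$. It shows that $\exp^*(b_1\wedge b_2)$ is non-zero at almost all $j+\chi$. Since $\mathsf f$ is non-zero on every component, $\omega_j\ne0$ as well.

**The exceptional point.** Suppose that $p$ splits and $p^{w/2}\in\{\alpha_1\alpha_2,\beta_1\alpha_2\}$. Then $\alpha_1$ and $\beta_1$ have slopes strictly between $0$ and $k_1+1$. By weak admissibility, $\beta_1\alpha_2$ is also a non-critical refinement.

By uniqueness, the two refinements give the same $\mathbf z$ up to a scalar. Exactly one of them equals $p^{w/2}$, so their exceptional points are different. Hence $\mathsf f/\operatorname{char}\mathbf H^2$ has no pole at all. The refinement different from $p^{w/2}$ supplies the interpolation at $\chi=1$. This proves (2) and (3). ∎

### 9.2. Proof of Corollary B

(1) First let $j\ge w/2$, and put $\kappa=j+\chi$. Then $L^{(p)}(V(\chi),1+j)\ne0$. So $\mathsf f(\kappa)\neq0$, and $\mathbf H^2$ vanishes at $\kappa$. The local groups $H^2(\mathbb Q_v,V(\kappa)^*)$ vanish by purity. Hence $b_1(\kappa)$ and $b_2(\kappa)$ span $H^1(G_S,V(\kappa)^*)$. By Theorem A(2), $\exp^*$ is injective on their span, so $H^1_f=0$.

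Now let $j<w/2$. For a critical twist, the tangent space and the invariants of complex conjugation both have dimension 2. So Poitou–Tate duality gives
$$\dim H^1_f(\mathbb Q,V(\kappa)^*)=\dim H^1_f(\mathbb Q,V(\kappa)(1)).$$
The right side vanishes by the first case, applied to $\Pi^\vee$ and $w-1-j$.

(2) Let $V^+\subset V$ be the local subrepresentation with $\mathbb D_{\rm cris}(V^+)=\xi_1\otimes D_2$, for the ordinary refinement. Let $X$ be the dual Selmer group of [GLZ, §13.3], with $p$ inverted. Poitou–Tate duality gives an exact sequence
$$\mathbf H^1\to H^1_{\rm Iw}(\mathbb Q_p,(V^+)^*)\to X\to\mathbf H^2\to0.$$

The two constituents of $V^+$ are Tate twists of non-trivial unramified characters. Their Coleman maps are therefore isomorphisms, and together identify $\bigwedge^2H^1_{\rm Iw}(\mathbb Q_p,(V^+)^*)$ with $\Lambda$. Let $L_p$ be the image of $\mathbf z$. By Theorem A(2) and the rank one case of (7.1), for $\chi$ of conductor $p^c>1$ we have
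$$L_p(j+\chi)=c_j\Big(\frac{p^{2j}}{\alpha_1^2\alpha_2\beta_2}\Big)^cG(\chi)^2\,L(V(\chi),1+j),\qquad c_j\ne0.$$
This is the interpolation property characterising the $p$-adic Asai $L$-function. The exact sequence and Theorem A(3) show that $\operatorname{char}_\Lambda X$ divides $L_p$. ∎
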